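\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\title[Chern-Ricci flat balanced metrics without weighted analysis]{Chern-Ricci flat balanced metrics on crepant resolutions, without weighted analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

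\begin{document}

\begin{abstract}
Giusti and Spotti used a gluing construction to produce Chern-Ricci flat balanced metrics on crepant resolutions of Calabi-Yau orbifolds with isolated singularities. We give a short proof of their theorem that needs no ALE metrics, no weighted spaces and no hypothesis on the linearized operator. It rests on a general fact, which we prove using classical linear estimates: in dimension at least three, the volume form of a balanced metric on a compact manifold can be lowered to any smaller one without changing the balanced class. In particular, the Gauduchon conjecture for balanced metrics holds.
\end{abstract}

\maketitle

\section{Introduction}

On a complex manifold with no K\"ahler metric, one looks for special hermitian metrics by combining a weak form of the equation $d\omega=0$ with a condition on the curvature. For an $n$-dimensional \emph{Calabi-Yau} manifold or orbifold, by which we mean one carrying a holomorphic volume form $\Omega$, a natural choice is to ask that $\omega$ be \emph{balanced} in the sense of Michelsohn \cite{M}, that is $d\omega^{n-1}=0$, and that its Chern-Ricci form $\Ric(\omega)=-\ddb\log\omega^n$ vanish. In the compact case the second condition says that $\omega^n$ is a constant multiple of $i^{n^2}\Omega\wedge\overline{\Omega}$. Such metrics solve the conformally balanced equation of the Hull-Strominger system.

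Giusti and Spotti \cite[Theorem 1.1]{GS} showed that these metrics pass from a compact orbifold with isolated singularities to its crepant resolutions, provided that a certain Schr\"odinger operator on the orbifold has no kernel. Fusi and Giusti \cite[Theorem 2]{FG} later removed this assumption. Both proofs glue in Joyce's Ricci-flat ALE metrics \cite{J} and invert a linearized operator in weighted H\"older spaces, uniformly as the exceptional set shrinks. The goal of this paper is to prove the result without any of this analysis, in the following form.

\begin{theorem}\label{main}
Let $\tilde M$ be a compact Calabi-Yau orbifold of dimension $n\geq3$ with isolated singularities, let $\tilde\omega$ be a balanced metric on $\tilde M$, and let $\pi:M\to\tilde M$ be a crepant resolution. Then $M$ admits a Chern-Ricci flat balanced metric.

Moreover, let $E^i_j$ be the exceptional divisors over the $j$-th singular point, and let $a^i_j$ be real numbers such that $-\sum_{i,j}a^i_jPD[E^i_j]$ restricts to a K\"ahler class on a neighborhood of the exceptional set. Then for every sufficiently small $\varepsilon>0$ there is a Chern-Ricci flat balanced metric $\hat\omega$ on $M$ with
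\begin{equation}\label{class}
[\hat\omega^{n-1}]=\pi^*[\tilde\omega^{n-1}]+(-1)^{n-1}\varepsilon^{2n-2}\Big(\sum_{i,j}a^i_jPD[E^i_j]\Big)^{n-1}.
\end{equation}
\end{theorem}

This contains the theorem of \cite{GS}. The numbers $a^i_j$ used there are those for which $-\sum_i a^i_jPD[E^i_j]$ is the K\"ahler class of the $j$-th ALE metric, so they satisfy our condition. The hypotheses of \cite{GS} also force $n\geq3$, since balanced metrics on surfaces are K\"ahler. We assume nothing about a kernel, and $\tilde\omega$ need not be Chern-Ricci flat.

The proof consists of two independent steps. The first is to write down some balanced metric in the class \eqref{class}, with no control on its curvature, which takes only cut-off functions. The second takes place on $M$ with $\varepsilon$ fixed, and is the following statement.

\begin{theorem}\label{volume}
Let $(X,\omega)$ be a compact hermitian manifold of dimension $n\geq3$, and let $\mu$ be a smooth volume form with $0<\mu<\omega^n$ everywhere. Then there are a smooth real $(n-2,n-2)$-form $\theta$ and a smooth hermitian metric $\hat\omega$ such that
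\[
\hat\omega^{n-1}=\omega^{n-1}+\ddb\theta,\qquad \hat\omega^n=\mu.
\]
\end{theorem}

This is the form-type Calabi-Yau equation of Fu, Wang and Wu \cite{FWW}, who solved it on flat tori when $\mu/\omega^n$ is a constant less than $1$. Its solvability up to a constant factor on every balanced manifold is known as the Gauduchon conjecture for balanced metrics (see \cite[Section 4]{T}). It was established on manifolds admitting a K\"ahler metric \cite{TW} or an astheno-K\"ahler metric \cite{STW}, and under further conditions on an auxiliary metric in \cite{Ge,H}. We know of no earlier proof in general.

The equation is one scalar condition on a whole form $\theta$, and we use this freedom as Nash did for isometric embeddings. Adding a rapidly rotating term to $\theta$, a \emph{spiral}, lowers the volume form by a prescribed factor up to a small error. We remove the error by multiplying $\theta$ by a function close to $1$. The key observation is that, as soon as the volume form is smaller than $\omega^n$, the inequality of arithmetic and geometric means gives the resulting linearized operator a negative zeroth order term. The maximum principle then inverts it.

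Several of these ingredients are borrowed. Spirals come from \cite{N1}, and reaching an exact smooth solution through finitely many corrected oscillations is the scheme of the smooth embedding theorem \cite{N2,Gr,Gu}. Our spiral is a local variant of the one-variable solutions on tori in \cite{FWW}, where potentials of the form $u\eta^{n-2}$ also appear. A good sign of the zeroth order term is taken as a hypothesis in \cite{Ge} and in \cite[Theorems 3 and 4]{FG}, whereas here it is produced by the construction. The first half of Lemma \ref{linear} is the classical Cordes-Nirenberg estimate \cite{C}, and the cut-off in Section \ref{step2} adapts the idea of \cite[Lemma 2.7]{GS}. No statement from \cite{GS} or \cite{FG} is used.

In Section 2 we construct the background metric. In Section 3 we prove Theorem \ref{volume} and deduce Theorem \ref{main}. Section 4 records some consequences for other balanced manifolds.

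\section{The background metric}

Let $(\tilde M,\tilde\omega)$ be a compact balanced orbifold of dimension $n\geq 3$ with isolated singularities. Let $\pi:M\to\tilde M$ be a resolution, biholomorphic over the smooth locus and not necessarily crepant, and let $E$ be the preimage of the singular set. This section is devoted to the following fact.

\begin{proposition}\label{background}
Let $D$ be a real divisor supported in $E$, and suppose that on a neighborhood of $E$ the class $-PD[D]$ contains a K\"ahler form $\kappa$. Then for all sufficiently small $\varepsilon>0$ there is a balanced metric $\omega$ on $M$ with
\[
[\omega^{n-1}]=\pi^*[\tilde\omega^{n-1}]+\varepsilon^{2n-2}(-PD[D])^{n-1}.
\]
\end{proposition}

\subsection{Notation}
Given a hermitian metric $\omega$, we identify a real $(n-1,n-1)$-form $\Psi$ with the hermitian endomorphism of $\Lambda^{1,0}$ defined by
\begin{equation}\label{endo}
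i\xi\wedge\overline{\zeta}\wedge\Psi=\tfrac1n\langle\Psi\xi,\zeta\rangle\,\omega^n,
\end{equation}
normalized so that $\omega^{n-1}$ is the identity $I$. Positivity of $\Psi$ does not depend on $\omega$. If a metric $\eta$ has eigenvalues $t_1,\dots,t_n$ with respect to $\omega$, then $\eta^{n-1}$ has eigenvalues $\prod_{k\neq j}t_k$. Hence, as observed in \cite{M}, every smooth $\Psi>0$ equals $\eta^{n-1}$ for a unique smooth hermitian metric $\eta$, and
\begin{equation}\label{root}
\det\Psi=(\eta^n/\omega^n)^{n-1}.
\end{equation}

Around each singular point choose a chart $B/G$, where $B=\{|z|<R\}$ and $G\subset U(n)$ acts freely on $B\setminus\{0\}$, such that $\tilde\omega$ agrees at the origin with $\omega_o=\ddb|z|^2$. We take the charts disjoint, and so small that $\kappa$ is defined on their preimage $W\subset M$. The formulas below are to be applied in each chart, and all potentials are made $G$-invariant by averaging. Fix a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

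\subsection{Step 1: the exceptional class}
Since $n\geq3$, we have $H^2(B\setminus\{0\},\R)=0$ and $H^1(B\setminus\{0\},\mathcal O)=0$ (see \cite{S} for the latter). Thus $\kappa=\ddb\psi$ on $W\setminus E$ for a real function $\psi$. The closed form
\[
\beta:=\kappa-\ddb\big(\chi(4|z|/R)\,\psi\big)
\]
equals $\kappa$ where $|z|\leq R/4$ and vanishes where $|z|\geq R/2$, so it extends by zero to $M$. Both $[\beta]$ and $-PD[D]$ come from $H^2_c(W,\R)$, and they agree in $H^2(W,\R)$. The map between these two groups is injective because $H^1(S^{2n-1}/G,\R)=0$. Therefore $[\beta]=-PD[D]$ on $M$.

\subsection{Step 2: the orbifold class}\label{step2}
By the local $\p\overline\p$-lemma, the closed form $\tilde\omega^{n-1}-\omega_o^{n-1}$ equals $\ddb\nu$ on $B$ for a smooth real form $\nu$. Since $\ddb\nu$ vanishes at the origin, we may subtract from $\nu$ its Taylor polynomial of degree two and assume that $\nu=O(|z|^3)$. For $0<r<R/8$, let $\tau$ be a smooth convex nondecreasing function which is constant near $0$ and satisfies $\tau(t)=t$ for $t\geq r^2$. Set
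\[
\Phi:=\ddb\big(\tau(|z|^2)\,\omega_o^{n-2}+\chi(|z|/r)\,\nu\big).
\]
For $|z|\geq2r$ this is $\tilde\omega^{n-1}$, and we extend it by $\tilde\omega^{n-1}$ outside the charts. For $r\leq|z|\leq2r$ it is $\omega_o^{n-1}+O(r)$, and we fix $r$ so small that this is positive. For $|z|\leq r$ it is $\ddb\tau(|z|^2)\wedge\omega_o^{n-2}\geq0$, and it vanishes near the origin. So $\Phi$ pulls back to a smooth closed form on $M$. This form represents $\pi^*[\tilde\omega^{n-1}]$, because $\Phi-\tilde\omega^{n-1}$ is $\ddb$ of an orbifold form supported in $\{|z|\leq2r\}$.

\subsection{Step 3: the sum}
The closed form $\Phi+\varepsilon^{2n-2}\beta^{n-1}$ lies in the required class. On the preimage of $\{|z|\leq r\}$ it is positive for every $\varepsilon>0$, since there $\Phi\geq0$ and $\beta=\kappa>0$. On the rest of $M$ the form $\Phi$ is uniformly positive, so the sum is positive for small $\varepsilon$. Its $(n-1)$-th root is the metric $\omega$, and Proposition \ref{background} is proved. \qed

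\section{The deformation argument}

We now forget the orbifold and fix a compact hermitian manifold $(X,\omega)$ of dimension $n\geq3$.

\subsection{The strategy}
For a real $(n-2,n-2)$-form $\theta$ put $\Psi_\theta:=\omega^{n-1}+\ddb\theta$, regarded as an endomorphism through \eqref{endo}. By \eqref{root}, Theorem \ref{volume} asks for a smooth solution of
\begin{equation}\label{equation}
\det\Psi_\theta=f,\qquad\Psi_\theta>0,
\end{equation}
where $f=(\mu/\omega^n)^{n-1}$ takes values in $(0,1)$.

\begin{definition}
The form $\theta$ is \emph{positive} if $i\xi\wedge\overline\xi\wedge i\zeta\wedge\overline\zeta\wedge\theta>0$ for all linearly independent $(1,0)$-covectors $\xi,\zeta$. It is \emph{admissible} if it is smooth and positive, $\Psi_\theta>0$, and $\det\Psi_\theta<1$ everywhere.
\end{definition}

The form $\omega^{n-2}$ is positive, and positivity is preserved by $C^0$-small perturbations. We will find an admissible $\theta$ with $\det\Psi_\theta>f$, and then lower its determinant to $f$ in finitely many exact steps.

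For a family of tensors depending on a large parameter $\lambda$, we write $T_\lambda=O_*(\lambda^s)$ if $\|T_\lambda\|_{C^\ell}\leq C_\ell\lambda^{s+\ell}$ for all $\ell\geq0$. Exponents add under products, and differentiation raises them by one. By interpolation, $\|T_\lambda\|_{C^{0,\alpha}}\leq C\lambda^{s+\alpha}$. Constants denoted by $C$ never depend on $\lambda$.

\subsection{Spirals}
By an \emph{amplitude} we mean a smooth function $b:X\to(-1,1)$ with compact support in a holomorphic chart.

\begin{lemma}\label{spiral}
Let $\Psi$ be a smooth positive $(n-1,n-1)$-form and $b$ an amplitude. There are real $(n-2,n-2)$-forms $\gamma_\lambda=O_*(\lambda^{-2})$ such that
\[
\Psi+\ddb\gamma_\lambda=S_\lambda+O_*(\lambda^{-1}),
\]
where $S_\lambda=O_*(1)$ is real and $\Psi^{-1}S_\lambda$ has eigenvalues $1+b,1-b,1,\dots,1$. In particular $\Psi+\ddb\gamma_\lambda$ is uniformly positive for large $\lambda$, and
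\begin{equation}\label{approx}
\det(\Psi+\ddb\gamma_\lambda)=(1-b^2)\det\Psi+O_*(\lambda^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Psi=\eta^{n-1}$, let $z$ be the coordinates of the chart, and put $x=z_1+\overline z_1$. The Gram-Schmidt process gives smooth $(1,0)$-forms $\varphi_1,\dots,\varphi_n$ such that $\varphi_1=\rho\,dz_1$ with $\rho>0$, and $\eta=\sum e_j$ with $e_j=i\varphi_j\wedge\overline\varphi_j$. Using $n\geq3$, define
\[
\sigma:=(n-1)!\,b\;i\varphi_2\wedge\overline\varphi_3\wedge e_4\wedge\dots\wedge e_n,\qquad
\gamma_\lambda:=-\lambda^{-2}\rho^2\big(e^{i\lambda x}\sigma+e^{-i\lambda x}\overline\sigma\big),
\]
extended by zero. We have $\ddb e^{\pm i\lambda x}=-\lambda^2\rho^{-2}e^{\pm i\lambda x}e_1$, and the terms of $\ddb\gamma_\lambda$ in which the exponentials are differentiated at most once are $O_*(\lambda^{-1})$. So the expansion holds with
\[
S_\lambda:=\Psi+e_1\wedge\big(e^{i\lambda x}\sigma+e^{-i\lambda x}\overline\sigma\big).
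\]
The eigenvalues of $\Psi^{-1}S_\lambda$ are those of the matrix $\big(n\,i\varphi_j\wedge\overline\varphi_k\wedge S_\lambda/\eta^n\big)_{j,k}$. This is the identity matrix, except for the entries $-be^{i\lambda x}$ and $-be^{-i\lambda x}$ in positions $(3,2)$ and $(2,3)$. The lemma follows.
\end{proof}

\begin{lemma}\label{factor}
Every smooth function $f:X\to(0,1)$ is a finite product $\prod_l(1-b_l^2)$, where the $b_l$ are amplitudes that can be taken as small as we wish in $C^0$.
\end{lemma}

\begin{proof}
Choose finitely many smooth functions $\chi_j$, compactly supported in charts, with $\sum\chi_j^2=1$. The function $q(t)=t\sqrt{(1-e^{-t^2})/t^2}$ is smooth on $\R$ and satisfies $1-q(t)^2=e^{-t^2}$ and $|q(t)|\leq|t|$. For a large integer $m$, take the amplitudes $q\big(\chi_j\sqrt{-(\log f)/m}\,\big)$, each repeated $m$ times.
\end{proof}

\begin{lemma}\label{start}
For every smooth $f:X\to(0,1)$ there is an admissible $\theta$ with $\det\Psi_\theta>f$.
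\end{lemma}

\begin{proof}
Let $\theta_0=t\omega^{n-2}$, with $t>0$ so small that $\Psi_{\theta_0}>0$ and $f<\sqrt f\det\Psi_{\theta_0}<1$. Write $\sqrt f=\prod_{l=1}^N(1-b_l^2)$. Define $\theta_l$ inductively by adding to $\theta_{l-1}$ the form $\gamma_\lambda$ that Lemma \ref{spiral} associates with $\Psi_{\theta_{l-1}}$ and $b_l$. If at each step $\lambda$ is large enough, then $\theta_l$ and $\Psi_{\theta_l}$ are positive, and $\det\Psi_{\theta_l}/\det\Psi_{\theta_{l-1}}$ is uniformly as close as we wish to $1-b_l^2$. Hence we can arrange that $f<\det\Psi_{\theta_N}<1$.
\end{proof}

\subsection{The linear estimate}
Fix $\alpha=1/10$ and $p=2n/\alpha$. By the Calder\'on-Zygmund inequality \cite[Corollary 9.10]{GT}, there is $K=K(n)\geq1$ such that $\|D^2v\|_{L^p}\leq K\|\Delta v\|_{L^p}$ for all $v\in C^2_c(\R^{2n})$. Put $\delta:=1/(8nK)$. It will be important that $\delta$ depends only on $n$.

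\begin{lemma}\label{linear}
Let $L_\lambda$ be real linear second order operators on $X$ whose coefficients are $O_*(1)$. Suppose that there are a constant $c>0$ and a Riemannian metric $g$ such that, for all large $\lambda$,
\begin{itemize}
\item[(i)] $L_\lambda1\leq-c$;
\item[(ii)] the principal symbol of $L_\lambda$ at $\xi$ lies between $(1-\delta)|\xi|_g^2$ and $(1+\delta)|\xi|_g^2$.
\end{itemize}
Then for large $\lambda$ the map $L_\lambda:C^{2,\alpha}(X)\to C^{0,\alpha}(X)$ is invertible, and $\|L_\lambda^{-1}\|\leq C\lambda^{2\alpha}$.
\end{lemma}

\begin{proof}
Evaluating $L_\lambda u$ at a point where $|u|$ is largest and using (i), we get $\|u\|_{C^0}\leq c^{-1}\|L_\lambda u\|_{C^0}$. So $L_\lambda$ is injective, and it is invertible because it has index zero, like the Laplacian. It remains to bound $\|u\|_{C^{2,\alpha}}$ when $\|L_\lambda u\|_{C^{0,\alpha}}=1$.

Cover $X$ by finitely many real charts, independent of $\lambda$, in which $g^{-1}$ is within $\delta/2$ of the identity in operator norm. In each of them write $L_\lambda=P^{jk}\p_j\p_k+P^j\p_j+P^0$. By (ii) the matrix $(P^{jk})$ is within $2\delta$ of the identity, so $|\Delta v-P^{jk}\p_j\p_kv|\leq|D^2v|/(2K)$. For $v$ compactly supported in the chart, this gives
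\[
\|D^2v\|_{L^p}\leq2K\|P^{jk}\p_j\p_kv\|_{L^p}.
\]
Applying this to the products of $u$ with a fixed partition of unity, and using Morrey's embedding, we obtain $\|u\|_{C^{1,1-\alpha}}\leq C\|u\|_{W^{2,p}}\leq C(1+\|u\|_{C^1})$. The last term is absorbed by interpolation with the $C^0$ bound, so
\begin{equation}\label{cordes}
\|u\|_{C^{1,1-\alpha}}\leq C.
\end{equation}

Now, in a chart containing the ball of radius $2/\lambda$ about a given point $x$, set
\[
w(y):=\lambda^2\big(u(x+y/\lambda)-u(x)-Du(x)\,y/\lambda\big),\qquad|y|<2.
\]
By \eqref{cordes} we have $|w|\leq C\lambda^\alpha$. Moreover
\[
P^{jk}(x+y/\lambda)\,\p_j\p_kw(y)=\big(L_\lambda u-P^j\p_ju-P^0u\big)(x+y/\lambda).
\]
As functions of $y$, the coefficients are uniformly elliptic and bounded in $C^1$, and the right hand side is bounded in $C^{0,\alpha}$ by \eqref{cordes}. The interior Schauder estimate \cite[Corollary 6.3]{GT} bounds $D^2w$ in $C^{0,\alpha}(\{|y|<1\})$ by $C\lambda^\alpha$. Scaling back, $|D^2u|\leq C\lambda^\alpha$, and the H\"older quotients of $D^2u$ at distances less than $1/\lambda$ are at most $C\lambda^{2\alpha}$. At larger distances the same bound follows from the one on $|D^2u|$.
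\end{proof}

\subsection{The fixed point}
We can now remove the error in \eqref{approx}.

\begin{proposition}\label{exact}
If $\theta$ is admissible and $b$ is an amplitude with $|b|\leq\delta/2$, then there is an admissible $\theta'$ with $\det\Psi_{\theta'}=(1-b^2)\det\Psi_\theta$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{spiral} to $\Psi_\theta$ and $b$, and put $\theta_\lambda:=\theta+\gamma_\lambda$ and $\Psi_\lambda:=\Psi_{\theta_\lambda}$. We look for $\theta'=(1+u)\theta_\lambda$, with $u$ a real function. Define
\[
A_\lambda u:=\Psi_\lambda^{-1}\,\ddb(u\theta_\lambda),\qquad L_\lambda u:=\tr A_\lambda u,
\]
so that $\Psi_{\theta'}=\Psi_\lambda(I+A_\lambda u)$. The coefficients of $A_\lambda$ are $O_*(1)$, because this is true of $\Psi_\lambda^{-1}$ and of the derivatives of $\theta_\lambda$ up to order two. Write $\det(I+A)=1+\tr A+Q(A)$, where the polynomial $Q$ has only terms of degree at least two. By \eqref{approx}, the equation to be solved is
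\begin{equation}\label{scalar}
L_\lambda u+Q(A_\lambda u)=h_\lambda,\qquad h_\lambda:=\frac{(1-b^2)\det\Psi_\theta}{\det\Psi_\lambda}-1=O_*(\lambda^{-1}).
\end{equation}

Let us check the hypotheses of Lemma \ref{linear}. Since $\ddb\theta_\lambda=\Psi_\lambda-I$, the inequality of arithmetic and geometric means gives
\[
L_\lambda1=n-\tr\Psi_\lambda^{-1}\leq n-n(\det\Psi_\lambda)^{-1/n}.
\]
By \eqref{approx} we have $\det\Psi_\lambda\leq\max_X\det\Psi_\theta+C/\lambda$, and this maximum is less than $1$. This proves (i).

For a real covector $\xi\neq0$, the form $B_\xi:=i\xi^{1,0}\wedge\xi^{0,1}\wedge\theta$ is nonnegative and nonzero, as $\theta$ is positive. Hence $|\xi|^2_g:=\tr(\Psi_\theta^{-1}B_\xi)$ defines a Riemannian metric. The symbol of $L_\lambda$ is $\tr\big(\Psi_\lambda^{-1}(i\xi^{1,0}\wedge\xi^{0,1}\wedge\theta_\lambda)\big)$, which differs from $\tr(S_\lambda^{-1}B_\xi)$ by at most $C\lambda^{-1}|\xi|_g^2$. Since $(1-\delta/2)\Psi_\theta\leq S_\lambda\leq(1+\delta/2)\Psi_\theta$, we have
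\[
(1+\delta/2)^{-1}|\xi|_g^2\leq\tr(S_\lambda^{-1}B_\xi)\leq(1-\delta/2)^{-1}|\xi|_g^2,
\]
and (ii) follows for large $\lambda$.

Denote by $\|\cdot\|$ the norm of $C^{0,\alpha}$. By Lemma \ref{linear}, the operator $T:=A_\lambda L_\lambda^{-1}$ satisfies $\|Tv\|\leq C\lambda^{3\alpha}\|v\|$. With $v=L_\lambda u$, equation \eqref{scalar} becomes
\[
v=h_\lambda-Q(Tv).
\]
On the closed ball $\{\|v\|\leq\lambda^{-8\alpha}\}$ we have $\|Tv\|\leq C\lambda^{-5\alpha}$, and therefore
\[
\|Q(Tv)-Q(Tv')\|\leq C\big(\|Tv\|+\|Tv'\|\big)\|T(v-v')\|\leq C\lambda^{-2\alpha}\|v-v'\|.
\]
Also $\|h_\lambda\|\leq C\lambda^{\alpha-1}=C\lambda^{-9\alpha}$. So for large $\lambda$ the map $v\mapsto h_\lambda-Q(Tv)$ is a contraction of this ball into itself. Its fixed point gives a solution of \eqref{scalar} with $\|u\|_{C^{2,\alpha}}\leq C\lambda^{-6\alpha}$ and $\|A_\lambda u\|\leq C\lambda^{-5\alpha}$.

Thus $\theta'$ and $\Psi_{\theta'}$ are positive for large $\lambda$. This makes \eqref{scalar} elliptic at $u$, so $u$ is smooth by elliptic regularity \cite[Lemma 17.16]{GT}. Finally $\det\Psi_{\theta'}\leq\det\Psi_\theta<1$, so $\theta'$ is admissible.
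\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Take $\theta$ as in Lemma \ref{start}. By Lemma \ref{factor} we can write $f/\det\Psi_\theta=\prod_{l=1}^N(1-b_l^2)$ with $|b_l|\leq\delta/2$. Since $\delta$ does not depend on $\theta$, we can apply Proposition \ref{exact} to $b_1,\dots,b_N$ in turn. The resulting form solves \eqref{equation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $\pi$ is crepant, the holomorphic volume form of $\tilde M$ lifts to a holomorphic volume form $\Omega$ on $M$. Let $\omega$ be the metric given by Proposition \ref{background} for $D=\sum a^i_jE^i_j$. Choose $c>0$ so small that $\mu:=c\,i^{n^2}\Omega\wedge\overline\Omega<\omega^n$. The metric $\hat\omega$ of Theorem \ref{volume} is then balanced and Chern-Ricci flat, and $[\hat\omega^{n-1}]=[\omega^{n-1}]$ is the class \eqref{class}.

This proves the theorem whenever numbers $a^i_j$ as in the statement exist, which covers the setting of \cite{GS}. If they do not exist, only the first assertion has content, and by the same argument it suffices to find one balanced metric on $M$. By Hironaka's theorem (see \cite{BM}), $\tilde M$ has a resolution $M'$ obtained by blow-ups over the singular points. It carries an exceptional divisor $D'$ with $-D'$ relatively ample, so $M'$ is balanced by Proposition \ref{background}. A compact complex manifold bimeromorphic to a balanced one is balanced \cite{AB}, and so $M$ is balanced.
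\end{proof}

\begin{remark}
The construction also keeps $\hat\omega$ close to $\omega$ when $f$ is close to $1$. Suppose that $e^{-s}\leq f<1$ with $s\leq\delta^2/4$. In both uses of Lemma \ref{factor} we can take $m=1$, so that $|b_l|\leq\sqrt s$, and we can choose the charts so that no point lies in more than $2n+1$ of them. Each spiral, corrected or not, changes $\Psi_\theta$ by a factor between $1-|b_l|-o(1)$ and $1+|b_l|+o(1)$ as $\lambda\to\infty$. Hence we can achieve $|\hat\omega-\omega|_\omega\leq C(n)\sqrt s$. If one starts from the pre-gluing metrics of \cite{GS}, whose Chern-Ricci potentials tend to zero uniformly, one therefore obtains solutions with the same Gromov-Hausdorff limits as in that paper. We claim no such bound on the derivatives of $\hat\omega$.
\end{remark}

\section{Beyond the orbifold case}

Since Theorem \ref{volume} requires no approximate solution, it gives the Gauduchon conjecture for balanced metrics in every dimension $n\geq3$. (For $n=2$ the conjecture is Yau's theorem.)

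\begin{corollary}
Let $(X,\omega)$ be a compact balanced manifold of dimension $n\geq3$. Every real $(1,1)$-form representing $c_1^{BC}(X)$ is the Chern-Ricci form of a balanced metric $\hat\omega$ with $[\hat\omega^{n-1}]=[\omega^{n-1}]$ in Bott-Chern cohomology.
\end{corollary}

\begin{proof}
Write the form as $\Ric(\omega)-\ddb F$, and apply Theorem \ref{volume} to $\mu=e^{F-\max F-1}\omega^n$.
\end{proof}

In particular, every balanced class on a compact Calabi-Yau threefold contains a Chern-Ricci flat metric. This applies on both sides of a conifold transition: to the small resolutions considered in \cite[Section 4]{GS}, and to the balanced smoothings of Fu, Li and Yau \cite{FLY}. The latter include the connected sums $\#_k(S^3\times S^3)$ with $k\geq2$, for which the question was raised in \cite{FWW}.

\begin{thebibliography}{FWW}

\bibitem[AB]{AB} L. Alessandrini, G. Bassanelli, \emph{Modifications of compact balanced manifolds}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 1517--1522.

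\bibitem[BM]{BM} E. Bierstone, P. D. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. \textbf{128} (1997), 207--302.

\bibitem[C]{C} H. O. Cordes, \emph{\"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}, Math. Ann. \textbf{131} (1956), 278--312.

\bibitem[FG]{FG} E. Fusi, F. Giusti, \emph{Blowing up Chern-Ricci flat balanced metrics}, arXiv:2410.22241.

\bibitem[FLY]{FLY} J. Fu, J. Li, S.-T. Yau, \emph{Balanced metrics on non-K\"ahler Calabi-Yau threefolds}, J. Differential Geom. \textbf{90} (2012), 81--129.

\bibitem[FWW]{FWW} J. Fu, Z. Wang, D. Wu, \emph{Form-type Calabi-Yau equations}, Math. Res. Lett. \textbf{17} (2010), 887--903.

\bibitem[Ge]{Ge} M. George, \emph{Volume forms on balanced manifolds and the Calabi-Yau equation}, arXiv:2406.00995.

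\bibitem[Gr]{Gr} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[GS]{GS} F. Giusti, C. Spotti, \emph{A Kummer construction for Chern-Ricci flat balanced manifolds}, arXiv:2309.12909.

\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[Gu]{Gu} M. G\"unther, \emph{Zum Einbettungssatz von J. Nash}, Math. Nachr. \textbf{144} (1989), 165--187.

\bibitem[H]{H} L. Huang, \emph{The form-type Calabi-Yau equation on a class of complex manifolds}, arXiv:2406.12595.

\bibitem[J]{J} D. D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem[M]{M} M. L. Michelsohn, \emph{On the existence of special metrics in complex geometry}, Acta Math. \textbf{149} (1982), 261--295.

\bibitem[N1]{N1} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

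\bibitem[N2]{N2} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. \textbf{63} (1956), 20--63.

\bibitem[S]{S} G. Scheja, \emph{Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. \textbf{144} (1961), 345--360.

\bibitem[STW]{STW} G. Sz\'ekelyhidi, V. Tosatti, B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. \textbf{219} (2017), 181--211.

\bibitem[T]{T} V. Tosatti, \emph{Non-K\"ahler Calabi-Yau manifolds}, Contemp. Math. \textbf{644} (2015), 261--277.

\bibitem[TW]{TW} V. Tosatti, B. Weinkove, \emph{The Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions on a compact K\"ahler manifold}, J. Amer. Math. Soc. \textbf{30} (2017), 311--346.

\end{thebibliography}
\end{document}
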